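\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\PP}{\mathbb P}
\newcommand{\FF}{\mathbb F}
\newcommand{\cO}{\mathcal O}
\newcommand{\cX}{\mathcal X}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fz}{\mathfrak z}
\newcommand{\ddb}{\sqrt{-1}\partial\bar\partial}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\Bl}{Bl}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Vol}{Vol}

\begin{document}

\title[K\"ahler--Ricci shrinker threefolds]
{The classification of K\"ahler--Ricci shrinker threefolds with maximal volume growth}
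\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that there are exactly eight complete K\"ahler--Ricci shrinkers of complex dimension three with maximal volume growth. No curvature assumption is made. Six of them are asymptotically conical. Seven are toric, and the eighth is constructed on the blow-up of the threefold $A_2$ singularity.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

By a \emph{shrinker} we mean a complete K\"ahler manifold $(X^n,\omega)$ with a function $f$ whose gradient is real holomorphic and which satisfies
\[
\Ric(\omega)+\ddb f=\omega .
\]
We write $\Delta=\tr_\omega\ddb$ and $R=\tr_\omega\Ric(\omega)$, and fix the constant in $f$ by
\begin{equation}\label{eq:norm}
R+|\nabla^{1,0}f|^2=f+n .
\end{equation}
A shrinker has \emph{maximal volume growth} if $\lim_{r\to\infty}r^{-2n}\Vol B(p,r)>0$.

\subsection{Main results}

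Consider the following threefolds. Each has a proper birational map $\pi\colon X_i\to Y$ to an affine cone, and $F$ is the fiber over the vertex. A line bundle stands for its total space, $\FF_k$ is a Hirzebruch surface, and
\[
A_k=\{z_1^2+z_2^2+z_3^2=w^{k+1}\}\subset\C^4 .
\]

\begin{center}
\renewcommand{\arraystretch}{1.2}
\begin{tabular}{clcc}
\hline
 & & $Y$ & $F$\\
\hline
$X_0$ & $\C^3$ & $\C^3$ & point\\
$X_1$ & $\Bl_0\C^2\times\C$ & $\C^3$ & $\PP^1$\\
$X_2$ & $\cO_{\PP^2}(-1)=\Bl_0\C^3$ & $\C^3$ & $\PP^2$\\
$X_3$ & $\cO_{\PP^2}(-2)$ & $\C^3/\{\pm1\}$ & $\PP^2$\\
$X_4$ & $\cO_{\PP^1\times\PP^1}(-1,-1)=\Bl_0A_1$ & $A_1$ & $\PP^1\times\PP^1$\\
$X_5$ & blow-up of $X_2$ along a fiber of $X_2\to\PP^2$ & $\C^3$ & $\FF_1$\\
$X_6$ & blow-up of $X_2$ along a line in the zero section & $\C^3$ & $\PP^2\cup\FF_2$\\
$X_7$ & $\Bl_0A_2$ & $A_2$ & quadric cone\\
\hline
\end{tabular}
\end{center}

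\begin{theorem}[Classification]\label{thm:main}
Up to holomorphic isometry, there are exactly eight shrinkers of complex dimension three with maximal volume growth, one on each of $X_0,\dots,X_7$.
\end{theorem}

\begin{theorem}[The conical case]\label{thm:ac}
Exactly six shrinkers of complex dimension three are asymptotically conical. They are those on $X_0,X_2,X_3,X_4,X_6$ and $X_7$.
\end{theorem}

\begin{corollary}[Singularity models]\label{cor:flow}
Let $\omega_t$, $0\le t<T<\infty$, be a K\"ahler--Ricci flow on a compact threefold $M$ with $\lim_{t\to T}\int_M\omega_t^3>0$. Suppose that $\tau_i\to0$ and that $(M,\tau_i^{-1}\omega_{T-\tau_i},x_i)$ converges smoothly, as a pointed K\"ahler manifold, to a shrinker. Then the limit is one of the eight shrinkers above.
\end{corollary}

By \cite{EMT}, this applies to every Type~I singularity of such a flow.

In dimension two, Conlon--Deruelle--Sun \cite{CDS} showed that a shrinker whose scalar curvature tends to zero at infinity is either Gaussian or the example of Feldman--Ilmanen--Knopf \cite{FIK} on $\Bl_0\C^2$. The classification of all shrinker surfaces was completed in \cite{BCCD,LW}. In dimension three, the shrinkers on $X_1,X_2,X_3$ come from \cite{FIK}, and the one on $X_4$ is also given by the Calabi ansatz \cite{DW}.

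The manifolds $X_5$ and $X_6$ are toric. Noncompact toric shrinkers were studied by Cifarelli \cite{Cif}, and F.~Wang and Zhu \cite{FWZ} recently obtained complete toric shrinkers by a limiting construction. Existence on $X_5$ and $X_6$ may be covered by their work, and we claim no priority for it. We include these two cases because the argument for $X_7$ also applies to them. To our knowledge, the classification and the shrinker on $X_7$ have not appeared in the literature. We do not treat threefolds of smaller volume growth.

The proof has an algebraic part and an analytic part. By Sun--Zhang \cite{SZ} and Li--Zhang \cite{LZ}, a shrinker with maximal volume growth is a birational Fano fibration over a cone. We classify these fibrations in dimension three by the method of Mori and Mukai \cite{Mori,MM}, and find eight.

We then show that every candidate occurs. We compactify finite quotients of $X$ to Fano orbifolds, solve the soliton equation there, and move the divisor at infinity outward. The $C^0$ estimate uses convex analysis, following Wang--Zhu \cite{WZ}, Donaldson \cite{Don}, Berman--Berndtsson \cite{BB} and, in the non-toric case, Delcroix \cite{Del}. For $X_7$ it requires a strict inequality for a barycenter, which we verify by hand. The corresponding Calabi--Yau cone metric on $A_2$ is due to Li--Sun \cite{LS}. Finally, the uniqueness theorem of Esparza--Zhang \cite{EZ} turns the list of manifolds into a list of metrics.

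\subsection{Organization}
Section~\ref{sec:alg} recalls the structure theory of shrinkers and classifies the fibrations. Section~\ref{sec:real} reduces the soliton equation on $X_5,X_6,X_7$ to a real Monge--Amp\`ere equation. Section~\ref{sec:compact} solves it on the compact orbifolds, and Section~\ref{sec:limit} takes the limit. The main results are proved in Section~\ref{sec:proofs}.

\subsection*{Declaration on the use of AI}
The arguments and the text of this paper were produced by a large language model.

\section{Birational Fano fibrations in dimension three}\label{sec:alg}

\subsection{Shrinkers and Fano fibrations}

A \emph{cone} is a normal affine variety $Y$ with a $\C^*$-action such that $\cO(Y)$ is nonnegatively graded, with $\C$ in degree zero. Its unique fixed point $o$ is the \emph{vertex}. We use the following results.

\begin{theorem}\label{thm:known}
Let $(X,\omega,f)$ be a noncompact shrinker.
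\begin{enumerate}
\item \textup{(\cite[Theorem~3.1]{SZ})} $X$ is a quasi-projective variety with an algebraic $\C^*$-action. There is an equivariant projective morphism $\pi\colon X\to Y$ onto a cone, with $\pi_*\cO_X=\cO_Y$ and $-K_X$ relatively ample.
\item \textup{(\cite[Sections~4 and~7]{LZ})} The shrinker has maximal volume growth if and only if $\pi$ is birational. It is asymptotically conical if and only if $\pi$ is biholomorphic outside a compact set.
\item \textup{(\cite[Theorem~1.2]{EZ})} Any other shrinker metric on the complex manifold $X$ is the pullback of $\omega$ by a biholomorphism.
\end{enumerate}
\end{theorem}

As a holomorphic map, $\pi$ is the Remmert reduction of $X$, so it depends only on the complex manifold.

\begin{definition}
A smooth threefold $X$ with a $\C^*$-action is \emph{admissible} if it has an equivariant projective birational morphism $\pi\colon X\to Y$ to a cone, with $-K_X$ relatively ample. We put $F=\pi^{-1}(o)$. The \emph{degree} of a compact curve $\Gamma\subset X$ is $-K_X\cdot\Gamma$.
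\end{definition}

\begin{proposition}\label{prop:list}
The admissible threefolds are exactly $X_0,\dots,X_7$.
\end{proposition}

The set $F$ is connected and contains every invariant compact subvariety. Letting $t\to0$ in $\C^*$ shows that every compact curve is numerically equivalent to an effective cycle in $F$.

We first check that the eight manifolds are admissible, and record their curves of low degree.
\begin{itemize}
\item On $X_1$, the curve $F$ has degree $1$. On $X_2$, the lines in $F$ have degree $2$.
\item On $X_3,X_4,X_7$, the lines in $F$ have degree $1$. The manifold $X_7$ is smooth: in the chart $z=wz'$, which contains the singular point of $F$, its equation is $\sum z_i'^2=w$.
\item On $X_5$, the fibers and the negative section of $\FF_1$ have degree $1$.
\item On $X_6$, the lines in $\PP^2$ and the fibers of $\FF_2$ have degree $1$. The two surfaces meet along a line, which is the negative section of $\FF_2$.
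\end{itemize}
In each case these curves generate the relative cone of curves, so $-K_X$ is relatively ample.

\subsection{Extremal contractions}

Let $X$ be admissible. By the relative cone theorem \cite[Theorem~3.25]{KM}, the cone $\overline{NE}(X/Y)$ is generated by finitely many curves, and each extremal ray has a contraction $\varphi\colon X\to X'$ over $Y$. This contraction is birational. It is also equivariant, because $\C^*$ is connected.

We use Mori's classification \cite[Theorem~3.3 and Corollary~3.4]{Mori} in its relative form. It says that the exceptional locus of $\varphi$ is a prime divisor $E$ and that one of the following holds.
\begin{enumerate}
\item[(a)] $X'$ is smooth, and $\varphi$ is the blow-up of a point or of a smooth irreducible curve $Z$.
\item[(b)] $E$ is an irreducible quadric surface with normal bundle $\cO(-1)$.
\item[(c)] $E\cong\PP^2$ has normal bundle $\cO(-2)$, and $X'$ is analytically $\C^3/\{\pm1\}$ at $\varphi(E)$.
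\end{enumerate}
Call a divisor \emph{special} if it is an irreducible quadric with normal bundle $\cO(-1)$, or a plane with normal bundle $\cO(-2)$. Call an extremal ray special if its exceptional divisor is special. The next lemma is the relative version of a lemma in \cite{MM}.

\begin{lemma}\label{lem:down}
If the ray is not special, then $X'$ is admissible.
\end{lemma}

\begin{proof}
We are in case (a). Let $Z$ be the center and $c$ its codimension. If $\Gamma\not\subset Z$ is an irreducible compact curve with strict transform $\widetilde\Gamma$, then
\begin{equation}\label{eq:degree}
0<-K_X\cdot\widetilde\Gamma=-K_{X'}\cdot\Gamma-(c-1)\,E\cdot\widetilde\Gamma .
\end{equation}
So $\Gamma$ has positive degree. The cone $\overline{NE}(X'/Y)$ is the image of $\overline{NE}(X/Y)$, hence is generated by finitely many curves. It remains to exclude the case that $Z$ is a compact curve of degree $d\le0$.

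If $Z$ has genus $g$, then $0<K_X^2\cdot E=d+2-2g$, so $g=0$. Write its normal bundle as $\cO(a)\oplus\cO(b)$, with $a\ge b$ and $a+b=d-2$. The section of $E$ given by the subbundle $\cO(a)$ has degree $d-a\ge1$. Thus $d-2\le2a\le2d-2$, which forces $d=0$ and $a=b=-1$. Then $E\cong\PP^1\times\PP^1$ has normal bundle $\cO(-1,-1)$, and the ray is special.
\end{proof}

\begin{lemma}\label{lem:special}
If $\pi$ is not an isomorphism and all extremal rays are special, then $X$ is $X_3$, $X_4$ or $X_7$.
\end{lemma}

\begin{proof}
Let $E\subset F$ be the divisor of one ray, and suppose that $F\ne E$. Since $F$ is connected, some curve in $F$ has positive intersection with $E$. Hence so does some extremal ray. Its divisor $E'$ is different from $E$ and meets $E$ along a curve $\Gamma$. As $\cO_{E'}(-E')$ is ample, $E'\cdot\Gamma<0$. But every effective Cartier divisor on a plane or an irreducible quadric is nef, so $E'|_E\cdot\Gamma\ge0$. This is a contradiction, so $F=E$.

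A compact curve disjoint from $E$ cannot be numerically equivalent to an effective cycle in $E$. Thus $\pi$ contracts exactly $E$, and $-E$ is relatively ample. Relative Kawamata--Viehweg vanishing gives $H^1(X,\cO(-kE))=0$ for $k\ge0$. Therefore the graded ring of $\cO(Y)$ for the order of vanishing along $E$ is
\[
\bigoplus_{k\ge0}H^0(E,\cO_E(-kE)).
\]
This ring is generated in degree one. It follows that it is the tangent cone of $Y$ at $o$, and that $X=\Bl_oY$.

Suppose that $E$ is a quadric. Then $Y\subset\C^4$ is defined by a weighted homogeneous polynomial whose quadratic part has rank $3$ or $4$. Apply the equivariant Morse splitting lemma. The coordinate change preserves positive weights, so it is polynomial. We obtain $Y\cong A_k$ for some $k\ge1$. The blow-up has a chart $\sum z_i'^2=w^{k-1}$, so its smoothness gives $k\le2$.

Suppose that $E\cong\PP^2$. Then $\pi$ is of type (c). The index-one cover of $Y$ is a cone, after the action is composed with $t\mapsto t^2$, and it is smooth. A smooth cone is an affine space with homogeneous coordinates. These can be chosen to diagonalize the deck involution, which is then $-1$. Thus $X=X_3$.
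\end{proof}

\subsection{Blowing up}

\begin{proof}[Proof of Proposition~\ref{prop:list}]
We use induction on the relative Picard number. If it is zero, then $X=Y$ is a smooth cone, so $X=\C^3$. By Lemmas~\ref{lem:down} and~\ref{lem:special}, we may otherwise assume that $X=\Bl_ZX'$, where $X'$ is in the list and $Z$ is an invariant point or smooth irreducible curve.

Let $F'$ be the fiber of $X'$ over $o$. If $Z$ is compact, then $Z\subset F'$. Otherwise $Z$ is the closure of an orbit, and it meets $F'$ in exactly one point. By \eqref{eq:degree}, a compact curve $\Gamma\not\subset Z$ meeting $Z$ has degree at least $2$, and at least $3$ if $Z$ is a point.

\emph{Case $X'=X_0$.} If $Z$ is the origin, then $X=X_2$. If $Z$ is a curve, its ideal is generated by two homogeneous functions with independent differentials at $o$. These are part of a coordinate system, so $X=X_1$.

\emph{Case $X'=X_1$.} The center meets the degree-one curve $F'$, so $Z=F'$. Then $X$ is toric. Put $e=e_1+e_2$ and $v=e_1+e_2+e_3$. The maximal cones of its fan are
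\[
\langle e_i,e,v\rangle,\qquad\langle e_i,e_3,v\rangle,\qquad i=1,2 .
\]
This is also the fan of $X_5$.

\emph{Case $X'=X_2$.} Lines in $F'$ have degree $2$, so $Z$ is a curve. By \eqref{eq:degree}, any line other than $Z$ meets $Z$ in a scheme of length at most one. If $Z$ is compact, it is therefore a line, and $X=X_6$. If $Z$ is noncompact, it is transverse to $F'$. It is then the strict transform of a smooth invariant curve in $\C^3$. As in the first case, that curve is a coordinate axis, so $X=X_5$.

\emph{Case $X'=X_3,\dots,X_7$.} By the descriptions above, every point of $F'$ lies on a curve of degree one. Moreover, every irreducible curve in $F'$ meets a different curve of degree one. So no center $Z$ is possible.
\end{proof}

\section{The real Monge--Amp\`ere equation}\label{sec:real}

In Sections~\ref{sec:real}--\ref{sec:limit}, $X$ is one of $X_5,X_6,X_7$. We write a Hermitian metric on $-K_X$ additively as $\psi$, so that $e^{-\psi}$ is a volume form. Its curvature is $\omega_\psi=\ddb\psi$.

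\subsection{The toric cases}

Let $X$ be $X_5$ or $X_6$, and let $K$ be the compact three-torus. On the open orbit put $x_i=\log|t_i|^2$ and $\Omega_0=\bigwedge dt_i/t_i$. Set
\[
\fa=\fa_+=\fz=\R^3,\qquad\varpi=1,\qquad j=1,\qquad\kappa=0 .
\]
The anticanonical polyhedron is
\[
P=\widehat P=\{p:\langle v,p\rangle\ge-1\text{ for each primitive ray generator }v\}.
\]
Fix a primitive lattice vector $\eta$ in the interior of the support of the fan. It defines a $\C^*$-action which makes $X$ admissible.

\subsection{The blow-up of $A_2$}

Let $X=X_7$. The group $\C^*$ acts by $t\cdot(z,w)=(t^3z,t^2w)$, and we take $K=SO(3)\times S^1$. Let $Q=\{q\in\C^3:\sum q_i^2=1\}$. The open set $\{w\ne0\}$ has the double cover
\[
Q\times\C^*\longrightarrow X,\qquad(q,t)\longmapsto(t^3q,t^2).
\]
Its $K$-orbits are parametrized by $x=(s,y)$, where
\[
|q|^2=\cosh s,\quad s\ge0,\qquad y=\log|t|^2 .
\]
Let $\Omega_Q$ be an invariant holomorphic volume form on $Q$, and put $\Omega_0=\Omega_Q\wedge dt/t$. The residue volume form $\Omega$ of $A_2$ has weight $5$, so it is a multiple of $t^5\Omega_0$.

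Let $\mathcal H_a$ be the space of harmonic polynomials of degree $a$ in $z$. Then $\cO(A_2)=\bigoplus_{a,b\ge0}\mathcal H_aw^b$, and the summand $\mathcal H_aw^b$ vanishes to order $a+b$ along $F$. Since $K_X=\pi^*K_Y+F$,
\[
H^0(X,-kK_X)=\bigoplus_{a+b\ge k}\mathcal H_aw^b\,\Omega^{-k}.
\]
In the frame $\Omega_0^{-k}$, the sum of squares of an orthonormal basis of one summand is comparable to $e^{as+(3a+2b-5k)y}$. We therefore put
\begin{equation}\label{eq:P}
P=\{(a,\,3a+2b-5):a\ge0,\ b\ge0,\ a+b\ge1\}.
\end{equation}
Its union with its reflection in $\{p_1=0\}$ is the convex set
\[
\widehat P=\{p_2\ge3|p_1|-5,\ p_2\ge|p_1|-3\}.
\]
In this case we set $\fa=\R^2$, $\fa_+=\{s>0\}$, and
\[
\eta=(0,1),\qquad\fz=\R\eta,\qquad\varpi(p)=p_1,\qquad j(x)=\sinh s,\qquad\kappa=(1,0).
\]

\subsection{The equation and the barycenter}

In all three cases $\kappa\in\operatorname{int}P$ and $0\in\operatorname{int}\widehat P$. The function $j$ is log-concave on $\fa_+$ and invariant under translation by $\fz$.

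Each $\xi\in\fz$ defines a real holomorphic vector field $V_\xi$ on $X$. Its flow $\gamma_s$ commutes with $K$ and acts by $x\mapsto x+s\xi$. Let $\fz_+$ be the open cone of those $\xi$ for which $\langle\xi,\cdot\rangle$ is proper and bounded below on $P$. It contains $\eta$. For $\xi\in\fz_+$, the flow has positive weights on $Y$.

A $K$-invariant metric $\psi$ with $\omega_\psi>0$ determines a function $u$ on $\fa$ by
\[
e^{-\psi}=e^{-u(x)}|\Omega_0|^2 .
\]
For $X_7$ we extend $u$ evenly in $s$. Restricting to an orbit of a complex torus shows that $u$ is smooth, with $D^2u>0$. The function
\[
h_\xi^\psi=\frac d{ds}\Big|_{s=0}\gamma_s^*\psi=\langle\xi,\nabla u\rangle
\]
is smooth on $X$, and $V_\xi=\frac12\nabla^{\omega_\psi}h^\psi_\xi$. Suppose that $f=h_\xi^\psi$ satisfies
\begin{equation}\label{eq:soliton}
e^{-f}\omega_\psi^3=c\,e^{-\psi}
\end{equation}
for a constant $c>0$. Then $\Ric(\omega_\psi)+\ddb f=\omega_\psi$. Differentiating \eqref{eq:soliton} along $V_\xi$ gives $\Delta f-V_\xi f=-f$, which is \eqref{eq:norm}.

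\begin{lemma}\label{lem:MA}
Up to a constant factor,
\[
\omega_\psi^3=\frac{\varpi(\nabla u)\det D^2u}{j(x)}\,|\Omega_0|^2 .
\]
\end{lemma}

\begin{proof}
Only the case of $X_7$ needs a computation. Write
\[
q=\Bigl(\sqrt{1-q_3^2}\,\cos\theta,\ \sqrt{1-q_3^2}\,\sin\theta,\ q_3\Bigr).
\]
Then we may take $\Omega_Q=d\theta\wedge dq_3$, and
\[
\cosh s=|1-q_3^2|\cosh(2\operatorname{Im}\theta)+|q_3|^2 .
\]
Every orbit meets $\{q_3=0\}$, where the complex Hessian of $u$ is block diagonal. The $q_3$ entry is $u_s/\sinh s$. The block in $(\theta,\log t)$ has determinant $\det D^2u$.
\end{proof}

\begin{proposition}\label{prop:bary}
There is $\xi\in\fz_+$ such that the barycenter $\bar p$ of the measure $\varpi(p)e^{-\langle\xi,p\rangle}dp$ on $P$ annihilates $\fz$. If $X=X_7$, then moreover $\bar p_1>1$.
\end{proposition}

\begin{proof}
Consider the function $W(\xi)=\int_P\varpi e^{-\langle\xi,p\rangle}dp$ on $\fz$. It is lower semicontinuous and finite exactly on $\fz_+$, where it is strictly convex. Since $0\in\operatorname{int}\widehat P$, it tends to infinity with $|\xi|$. So it has a unique minimum point, and this is the required $\xi$.

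For $X_7$, write $\xi=\lambda\eta$. In the variables of \eqref{eq:P}, the measure is proportional to $ae^{-\lambda(3a+2b)}da\,db$. Integrate in $b$ first, and put $r=|a-1|$. The marginal density of $a$ is proportional to $(1-r)e^{\lambda r}$ for $a\le1$, and to $(1+r)e^{-3\lambda r}$ for $a\ge1$, with the same constant. Its total mass is
\[
N=\int_0^1(1-r)e^{\lambda r}dr+\frac1{3\lambda}+\frac1{(3\lambda)^2}.
\]
Its first moments in $r$ on the two sides are
\[
N_-=\int_0^1r(1-r)e^{\lambda r}dr,\qquad
N_+=\frac1{(3\lambda)^2}+\frac2{(3\lambda)^3}.
\]
The conditional mean of $b$ is $(1-a)_++1/(2\lambda)$. Hence, for every $\lambda>0$,
\[
\bar p_1=1+\frac{N_+-N_-}N,\qquad
\bar p_2=\frac{3N_+-N_-}N+\frac1\lambda-2 .
\]
At $\lambda=4/5$ we have $N_+=275/864$, $N_-\ge1/6$ and $N\ge157/144$. Therefore
\[
\bar p_2\le\frac{227}{314}-\frac34<0 .
\]
As $\bar p_2$ is decreasing in $\lambda$, its zero satisfies $\lambda<4/5$. At that zero, the inequality $e^{\lambda r}\le1-r+re^\lambda$ gives
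\[
N_-\le\frac{1+e^{4/5}}{12}<\frac{3.3}{12}<\frac{275}{864}<N_+ .
\]
Thus $\bar p_1>1$.
\end{proof}

For a large integer $m$, put
\[
P_m=P\cap\{\langle\eta,p\rangle\le m\},\qquad
\widehat P_m=\widehat P\cap\{\langle\eta,p\rangle\le m\},\qquad
H_m(x)=\max_{p\in\widehat P_m}\langle p,x\rangle .
\]
Let $\xi_m\in\fz$ minimize $\int_{P_m}\varpi e^{-\langle\cdot,p\rangle}dp$. Let $\nu_m$ be the probability measure on $P_m$ proportional to $\varpi e^{-\langle\xi_m,p\rangle}dp$, and let $\bar p^{\,m}$ be its barycenter. The truncated integrals converge to $W$ locally uniformly on $\fz_+$. So $\xi_m\to\xi$ and $\bar p^{\,m}\to\bar p$. In particular, there is $\delta>0$ such that, for all large $m$,
\begin{equation}\label{eq:bary}
\bar p^{\,m}=\kappa\quad\text{for }X_5,X_6,\qquad
\bar p^{\,m}-\kappa=(\delta_m,0)\text{ with }\delta_m\ge\delta\quad\text{for }X_7 .
\end{equation}

\section{Solitons on compact orbifolds}\label{sec:compact}

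\subsection{The compactifications}

Let $\C^*$ act on $X$ through $\eta$, and on $X\times\C$ by $t\cdot(z,\zeta)=(t\cdot z,t^m\zeta)$. Define the orbifold
\[
\cX_m=\bigl[\bigl((X\times\C)\setminus(F\times\{0\})\bigr)/\C^*\bigr].
\]
Its open subset $\{\zeta\ne0\}$ is $[X/\mu_m]$, where $\mu_m$ is the group of $m$-th roots of unity. The complexification of $K$ acts on $\cX_m$ through the first factor. We identify metrics on $-K_{\cX_m}$ with their pullbacks to $X$.

Fix a continuous proper function $\varrho\colon X\to[0,\infty)$ which vanishes exactly on $F$ and satisfies $\varrho(t\cdot z)=|t|^2\varrho(z)$.

\begin{lemma}\label{lem:orb}
For large $m$, $\cX_m$ is a compact Fano orbifold. Let $\phi_m$ be any smooth $K$-invariant metric on $-K_{\cX_m}$ with positive curvature, and let $u$ be its convex function.
\begin{enumerate}
\item The function $u-H_m$ is bounded, and $\nabla u$ maps $\fa_+$ diffeomorphically onto $\operatorname{int}P_m$.
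\item Let $l<m$ be large, and let $\phi_l$ be such a metric for $\cX_l$. As $\varrho\to\infty$,
\[
\phi_m-\phi_l=(m-l)\log\varrho+O(1),\qquad
\tr_{\omega_{\phi_m}}\omega_{\phi_l}=O(\varrho^{m-l}),\qquad
h^{\phi_m}_\eta\to m .
\]
\end{enumerate}
\end{lemma}

\begin{proof}
Give $-K_{X\times\C}$ its canonical linearization. If $\sigma\in H^0(X,-kK_X)$ has weight $h$, then $\sigma\zeta^i\partial_\zeta^{\otimes k}$ is invariant exactly when $h=m(k-i)$.

The anticanonical ring of $X$ is finitely generated over $\cO(Y)$. Choose $m$ larger than $h/k$ for each of finitely many homogeneous generators. At any point of $X$, some generator does not vanish. A power of it can be made invariant by multiplying by a power of $\zeta$, or by a power of a homogeneous function of positive weight on $Y$. Thus every point outside $F\times\{0\}$ is semistable. On the other hand, every section with $h=mk$ vanishes on $F$, so $F\times\{0\}$ is the unstable locus.

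All stabilizers on the semistable locus are finite, and the invariant functions are constant. So $\cX_m$ is a projective GIT quotient. The linearized bundle descends to the orbifold anticanonical bundle, which is therefore ample.

In (1), boundedness does not depend on the choice of metric. Take the Fubini--Study metric of a sufficiently divisible multiple of $-K_{\cX_m}$. Its sections are the $\mu_m$-invariant sections on $X$ of weight at most $mk$. The descriptions in Section~\ref{sec:real} then give $u=H_m+O(1)$. The assertion about $\nabla u$ follows from strict convexity and, for $X_7$, evenness in $s$.

For (2), let $S\subset X\setminus F$ be a local slice for the $\C^*$-action. Finitely many such slices suffice. The point $t\cdot z$, with $z\in S$ and $|t|$ large, has coordinates $(z,\zeta=t^{-m})$ in an orbifold chart of $\cX_m$. For a K\"ahler form $\omega_S$ on the slice, we get
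\[
\omega_{\phi_m}\asymp\omega_S+|t|^{-2m}\,|dt/t|^2,\qquad
e^{-\phi_m}\asymp|t|^{-2m}\,|dt/t|^2\wedge\omega_S^2 .
\]
This proves the first two claims. In the same chart, the smooth function $h_\eta^{\phi_m}$ equals $m$ on $\{\zeta=0\}$.
\end{proof}

We fix one such reference metric $\phi_m$ for each large $m$.

\subsection{The $C^0$ estimate}

On $\cX_m$, consider the equations
\begin{equation}\label{eq:path}
e^{-h_{\xi_m}^\psi}\,\omega_\psi^3=e^{-t\psi-(1-t)\phi_m},\qquad0<t\le1,
\end{equation}
for smooth $K$-invariant $\psi$ with $\omega_\psi>0$. We use three standard facts from \cite{Zhu,TZ}.
\begin{itemize}
\item The equation is solvable for small $t$.
\item Solvability is an open condition for $t\in(0,1)$.
\item A uniform bound for $|\psi-\phi_m|$ implies uniform bounds for all derivatives and a positive lower bound for $\omega_\psi$.
\end{itemize}
The proofs use the maximum principle, integration by parts and local elliptic estimates. They hold on compact orbifolds; see \cite{ShZ}.

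Let $\psi$ solve \eqref{eq:path}. Let $u$ and $u_0$ be the convex functions of $\psi$ and $\phi_m$, and let $v$ be the Legendre transform of $u$. Let $\mu$ be the probability measure on $\fa_+$ proportional to
\[
e^{-tu-(1-t)u_0}\,j\,dx .
\]
It is log-concave. It also decays exponentially, since $\kappa\in\operatorname{int}P_m$. By Lemma~\ref{lem:MA},
\begin{equation}\label{eq:transport}
(\nabla u)_*\mu=\nu_m .
\end{equation}
Put $x_*=\nabla v(\kappa)$, and let $x_\circ$ be its orthogonal projection to $\fz$.

\begin{lemma}\label{lem:moment}
For $t\in[t_0,1]$, we have $\int|x-x_\circ|\,d\mu\le C(m,t_0)$. For $t=1$, the constant is independent of $m$.
\end{lemma}

\begin{proof}
Integration by parts gives
\[
\int\bigl\langle t\nabla u+(1-t)\nabla u_0-\nabla\log j,\ x\bigr\rangle\,d\mu=\dim\fa .
\]
For $X_7$, we have $\langle\nabla\log j,x\rangle=s\coth s\le\langle\kappa,x\rangle+1$. So in all cases
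\[
t\int\langle\nabla u-\kappa,x\rangle\,d\mu+(1-t)\int\langle\nabla u_0-\kappa,x\rangle\,d\mu\le3 .
\]
By convexity, the second integrand is at least $u_0(x)-u_0(0)-\langle\kappa,x\rangle$, which is at least $-C(m)$. Using \eqref{eq:transport}, we obtain
\[
I:=\int\langle p-\kappa,\nabla v(p)\rangle\,d\nu_m\le C(m,t_0),
\]
and $I\le3$ if $t=1$.

Let $\tilde v(p)=v(p)-v(\kappa)-\langle p-\kappa,x_*\rangle$. This is a nonnegative convex function vanishing at $\kappa$, and
\[
I=\int\langle p-\kappa,\nabla\tilde v\rangle\,d\nu_m+\langle\bar p^{\,m}-\kappa,x_*\rangle .
\]
The first integrand is at least $\tilde v$. Since $x_*\in\fa_+$, the last term is at least $\delta|x_*-x_\circ|$ by \eqref{eq:bary}. Hence
\[
\int\tilde v\,d\nu_m\le\int\langle p-\kappa,\nabla\tilde v\rangle\,d\nu_m\le I,
\qquad|x_*-x_\circ|\le I/\delta .
\]

Fix a ball $B_{2r}(\kappa)\Subset\operatorname{int}P$. On it, the density of $\nu_m$ has a positive lower bound independent of $m$. The mean value inequality for convex functions then gives $\sup_{B_r(\kappa)}\tilde v\le CI$. Evaluating the tangent plane of $\tilde v$ at $p$ on this ball gives
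\[
r|\nabla\tilde v(p)|\le\langle p-\kappa,\nabla\tilde v(p)\rangle+CI .
\]
We integrate this against $\nu_m$ and use \eqref{eq:transport} to get $\int|x-x_*|\,d\mu\le CI$.
\end{proof}

\begin{lemma}\label{lem:osc}
Suppose that $\int|x|\,d\mu\le B$. Then, for each large $l\le m$,
\[
\sup_{\widehat P_l}|v-v(\kappa)|\le C(l,B).
\]
\end{lemma}

\begin{proof}
Since $\mu$ is log-concave, Borell's lemma \cite{Bor} bounds all its moments in terms of the first one. Thus
\[
\int|\nabla v|^{12}\,d\nu_m=\int|x|^{12}\,d\mu\le CB^{12}.
\]
On $P_l$ we have $\nu_m\ge c(l)\varpi\,dp$, and $\varpi^{-1/2}$ is integrable there. H\"older's inequality gives
\[
\int_{P_l}|\nabla v|^4\,dp\le
\Bigl(\int_{P_l}|\nabla v|^{12}\varpi\,dp\Bigr)^{1/3}
\Bigl(\int_{P_l}\varpi^{-1/2}\,dp\Bigr)^{2/3}\le C(l,B).
\]
As $\dim\fa\le3$, Morrey's inequality bounds the oscillation of $v$ on $P_l$. For $X_7$, the bound extends to $\widehat P_l$ by evenness.
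\end{proof}

\begin{proposition}\label{prop:compact}
For every large $m$, there is a smooth $K$-invariant solution $\psi_m$ of \eqref{eq:soliton} on $\cX_m$, with vector $\xi_m$ and some constant $c_m$. It can be chosen so that the following hold, with constants independent of $m$.
\begin{enumerate}
\item For each large $l\le m$, we have $\psi_m\ge\phi_l-C_l$ on $X$.
\item For each large $l\le m$, we have $\psi_m\le\phi_l+C_l$ on a fixed neighborhood of $F$.
\end{enumerate}
\end{proposition}

\begin{proof}
Fix $m$, and let $t\in[t_0,1)$. Since $j$ is invariant under $\fz$,
\[
\int\langle t\nabla u+(1-t)\nabla u_0,\ x_\circ\rangle\,d\mu=0 .
\]
The term involving $\nabla u$ vanishes by \eqref{eq:bary} and \eqref{eq:transport}. As $t<1$, the term involving $\nabla u_0$ vanishes too.

The gradient of $u_0$ is bounded. Since $0\in\operatorname{int}\widehat P_m$, we also have
\[
\langle\nabla u_0(x),x\rangle\ge u_0(x)-u_0(0)\ge c|x|-C .
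\]
Therefore
\[
0=\int\langle\nabla u_0,x_\circ\rangle\,d\mu\ge c\int|x|\,d\mu-C-C\int|x-x_\circ|\,d\mu .
\]
By Lemma~\ref{lem:moment}, the first moment of $\mu$ is bounded independently of $t$. Lemma~\ref{lem:osc} with $l=m$ then bounds the oscillation of $u-H_m$, and hence that of $\psi-\phi_m$. The total mass of the left side of \eqref{eq:path} does not depend on $\psi$, so $|\psi-\phi_m|$ is bounded as well. The continuity method now gives a solution at $t=1$.

Pull this solution back by the automorphism corresponding to $x_\circ\in\fz$, and add a constant. We may then assume that $x_\circ=0$ and $v(\kappa)=0$. Call the result $\psi_m$. Lemmas~\ref{lem:moment} and~\ref{lem:osc} give $|v|\le C_l$ on $\widehat P_l$, uniformly in $m$. Thus $u\ge H_l-C_l$, which proves (1).

By convexity, the same bound implies $v(p)\ge-C(1+|p|)$ on $\widehat P_m$. Since $\eta\in\fz_+$, there is a uniform constant $C'$ with $v(p)\ge-C-C'\langle\eta,p\rangle$. Hence
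\[
u(x)\le\sup_{p\in\widehat P}\langle p,x+C'\eta\rangle+C .
\]
Suppose that $x+C'\eta$ is nonpositive on the recession cone of $\widehat P$. Then the supremum is attained at a vertex, and it is at most $H_l(x)+C$.

In the toric cases, this condition on $x$ holds where the monomial generators of $\cO(Y)$ are small. For $X_7$ it reads $3y+|s|\le-3C'$, which holds where $|z|^2=e^{3y}\cosh s$ is small. So in both cases it holds on the intersection of the open orbit with a fixed neighborhood of $F$. This proves (2) by continuity.
\end{proof}

\section{The complete limit}\label{sec:limit}

Write $\omega_m=\omega_{\psi_m}$, $V_m=V_{\xi_m}$ and $f_m=h_{\xi_m}^{\psi_m}$, all regarded on $X$. On a compact orbifold shrinker, the maximum principle gives $R\ge0$. Hence \eqref{eq:norm} yields
\begin{equation}\label{eq:grad}
0\le V_mf_m=|\nabla^{1,0}f_m|^2\le f_m+3 .
\end{equation}
Fix a large $l_0$, and put $\phi=\phi_{l_0}$ and $\widehat\omega=\omega_\phi$. In this section $m>l_0$, and the constants are independent of $m$.

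\subsection{Local estimates}

\begin{lemma}\label{lem:local}
The functions $f_m$ and $\psi_m-\phi$ are uniformly bounded on compact subsets of $X$. The constants $c_m$ are bounded above and away from zero.
\end{lemma}

\begin{proof}
Let $\gamma_s$ be the flow of $V_m$. Then
\begin{equation}\label{eq:flow}
\gamma_s^*\psi_m-\psi_m=\int_0^sf_m\circ\gamma_r\,dr ,
\end{equation}
and $f_m$ is nondecreasing along the flow. So $f_m\le\gamma_1^*\psi_m-\psi_m$. By Proposition~\ref{prop:compact}, $f_m$ is uniformly bounded on a fixed neighborhood $U$ of $F$.

By \eqref{eq:grad}, we have $f_m\circ\gamma_s+3\le e^s(f_m+3)$. Since $\xi_m\to\xi\in\fz_+$, any compact set lies in $\gamma_s(U)$ for some $s$ independent of $m$. This bounds $f_m$ on that set, and \eqref{eq:flow} then bounds $\psi_m-\phi$.

The integral $\int_Xe^{-f_m}\omega_m^3$ is a fixed multiple of $\int_{P_m}\varpi e^{-\langle\xi_m,p\rangle}dp$, which tends to $W(\xi)$. The integral $\int_Xe^{-\psi_m}$ is bounded above by Proposition~\ref{prop:compact}(1), and below by the local estimate just proved. The ratio of these two integrals is $c_m$.
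\end{proof}

\begin{lemma}\label{lem:C2}
There are constants $A$ and $C$ such that $\tr_{\omega_m}\widehat\omega\le Ce^{A(\psi_m-\phi)}$ on $X$.
\end{lemma}

\begin{proof}
Put $S=\tr_{\omega_m}\widehat\omega$ and $L=\Delta_{\omega_m}-V_m$. The metric $\widehat\omega$ and the fields $V_m$ come from the compact orbifold $\cX_{l_0}$, and $\xi_m$ is bounded. So the curvature of $\widehat\omega$, the norm $|\mathcal L_{V_m}\widehat\omega|_{\widehat\omega}$ and the function $h_{\xi_m}^\phi$ are uniformly bounded.

The Chern--Lu inequality gives, for some constant $B\ge0$,
\[
\Delta_{\omega_m}\log S\ge\frac{\langle\Ric(\omega_m),\widehat\omega\rangle_{\omega_m}}S-BS .
\]
Since $\mathcal L_{V_m}\omega_m=\ddb f_m$, we also have
\[
V_mS=\tr_{\omega_m}\mathcal L_{V_m}\widehat\omega-\langle\ddb f_m,\widehat\omega\rangle_{\omega_m}.
\]
The soliton equation therefore gives $L\log S\ge-C-BS$. As $f_m\ge-3$,
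\[
L(\psi_m-\phi)=3-S-f_m+h_{\xi_m}^\phi\le C-S .
\]

Let $A=B+2$ and $G=\log S-A(\psi_m-\phi)$. Then $LG\ge S-C$. By Lemma~\ref{lem:orb}(2) and $A>1$, the function $G$ tends to $-\infty$ at infinity. It thus has a maximum point, at which $S\le C$. Together with $\psi_m-\phi\ge-C$, this bounds $G$ from above.
\end{proof}

\subsection{Convergence and completeness}

\begin{proposition}\label{prop:exist}
Each of $X_5,X_6,X_7$ carries a $K$-invariant shrinker.
\end{proposition}

\begin{proof}
By Lemma~\ref{lem:local}, the volume forms $\omega_m^3=c_me^{f_m-\psi_m}$ are locally uniformly bounded. With Lemma~\ref{lem:C2}, this shows that $\omega_m$ is locally uniformly equivalent to $\widehat\omega$.

Hence the local potentials of $\psi_m$ are bounded in $C^{1,\alpha}$, and $f_m$ is locally bounded in $C^\alpha$. The $C^{2,\alpha}$ estimate for the complex Monge--Amp\`ere equation with bounded Laplacian \cite{Wang} and Schauder theory now bound all derivatives locally. A subsequence converges smoothly to a metric $\psi$ with $\omega_\psi>0$. It solves \eqref{eq:soliton} with $f=h_\xi^\psi$, and it satisfies
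\[
|\nabla^{1,0}f|^2\le f+3,\qquad\psi\ge\phi_l-C_l\quad\text{for every large }l .
\]

The first inequality shows that $\sqrt{f+4}$ is Lipschitz for $\omega_\psi$. So completeness will follow once $f$ is shown to be proper.

Since $\xi\in\fz_+$, there are constants $c,C>0$ with $\langle\xi,p\rangle\ge c\langle\eta,p\rangle-C$ on $P$. By Lemma~\ref{lem:orb}(2),
\[
\liminf_{\varrho\to\infty}h_\xi^{\phi_l}\ge cl-C .
\]
Let $\gamma_s$ be the flow of $V_\xi$, and let $\Sigma$ be the compact set $\{\varrho=1\}$. For $z\in\Sigma$ and $s>0$, the monotonicity of $f$ along the flow gives
\[
f(\gamma_sz)\ge\frac{(\gamma_s^*\psi-\psi)(z)}s
\ge\frac1s\int_0^sh_\xi^{\phi_l}(\gamma_rz)\,dr-\frac{C_l'}s .
\]
The set $\gamma_r(\Sigma)$ leaves every compact set as $r\to\infty$. Conversely, every point with $\varrho$ large has the form $\gamma_sz$ with $z\in\Sigma$ and $s$ large. Thus $\liminf_{\varrho\to\infty}f\ge cl-C$. As $l$ is arbitrary, $f$ is proper.
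\end{proof}

\section{Proofs of the main results}\label{sec:proofs}

\begin{proof}[Proof of Theorems~\ref{thm:main} and~\ref{thm:ac}]
A shrinker threefold with maximal volume growth is admissible by Theorem~\ref{thm:known}(1) and~(2). By Proposition~\ref{prop:list}, it is biholomorphic to some $X_i$.

Each $X_i$ carries a shrinker. We take the Gaussian on $X_0$, and the product of the surface of \cite{FIK} with the Gaussian plane on $X_1$. The metrics on $X_2,X_3,X_4$ are those of \cite{FIK,DW}. The metrics on $X_5,X_6,X_7$ are given by Proposition~\ref{prop:exist}. Each of these shrinkers has maximal volume growth by Theorem~\ref{thm:known}(2), and it is unique by Theorem~\ref{thm:known}(3).

The eight manifolds are pairwise non-biholomorphic. Indeed, the table distinguishes them by the singularities of the Remmert reduction $Y$ and by its fibers of largest dimension.

Finally, $\pi$ is biholomorphic outside a compact set in every case except $X_1$ and $X_5$. Theorem~\ref{thm:ac} now follows from Theorem~\ref{thm:known}(2).
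\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:flow}]
We show that the limit $X$ has maximal volume growth. The argument deforms a rational curve, as is done for cylindrical limits in \cite[Section~3]{LZ}.

Suppose that $X$ does not have maximal volume growth. Then either $X$ is compact and Fano, or a general fiber of $\pi$ is a Fano manifold of positive dimension with trivial normal bundle. In both cases $X$ contains a free rational curve, that is, a nonconstant map $g\colon\PP^1\to X$ with $H^1(\PP^1,g^*TX\otimes\cO(-1))=0$.

Its linearized Cauchy--Riemann operator is surjective, and freeness is an open condition. The implicit function theorem therefore gives free rational curves $\Gamma_i\subset M$ with
\[
\int_{\Gamma_i}\omega_{T-\tau_i}=O(\tau_i),\qquad c_1(M)\cdot\Gamma_i=O(1).
\]
The limiting class $\alpha=[\omega_{T-\tau_i}]-2\pi\tau_ic_1(M)$ thus satisfies $\alpha\cdot\Gamma_i\to0$.

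On the other hand, $\alpha$ is nef and $\alpha^3>0$. By \cite{DP}, it contains a current with analytic singularities which dominates $\varepsilon\omega_0$ for some $\varepsilon>0$. A general deformation of the free curve $\Gamma_i$ is not contained in the singular set of this current. Hence $\alpha\cdot\Gamma_i\ge\varepsilon\int_{\Gamma_i}\omega_0$. The right side has a positive lower bound on the compact manifold $M$, which is a contradiction.
\end{proof}

\end{document}
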